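\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\C{{\bf C}}
\def\F{{\bf F}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cI{{\mathcal I}}
\def\cO{{\mathcal O}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\begin{document}

\title[Divisors on very general abelian varieties]{Optimal degree bounds for singularities of divisors on very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a very general polarized abelian variety of large dimension $g$ and degree
$d<2^{g-1}$, every divisor in the polarization is normal with rational
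singularities, and every other effective $\Q$-divisor in its class is log
terminal. This bound is optimal. If the second elementary divisor of the
polarization is $1$, the same holds for $d\le\gamma^g$, for any fixed
$\gamma<e$, and the constant $e$ is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Theta divisors have mild singularities, by theorems of Koll\'ar \cite{Ko1} and
of Ein and Lazarsfeld \cite{EL}. Debarre and Hacon \cite{DH} proved that this
persists for a polarization $\ell$ of degree $d$ on a simple abelian variety
$A$ of dimension $g>(d+1)^2/4$: the divisors in $\ell$ are normal with rational
singularities, and all other effective $\Q$-divisors of class $\ell$ are log
terminal. They conjectured that $d<g$ is enough, and Pareschi \cite{P} proved
it. Jiang and Liu \cite{JL} then treated nonsimple abelian varieties. In all
these results, the degree is at most linear in the dimension.

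We determine here the true range when $(A,\ell)$ is very general and $g$ is
large. It is exponential. Precise statements are in Theorems \ref{main} and
\ref{mult}, Corollary \ref{cor}, and Proposition \ref{opt}. In short, {\em the
conclusions of Debarre and Hacon hold whenever $d<2^{g-1}$, and they fail for
all polarizations of type $(1,2,\dots,2)$, whose degree is $2^{g-1}$.} More
precisely, {\em for a polarization of type $(d_1,\dots,d_g)$ and degree
$d\le\gamma^g$, with $\gamma<e$ fixed, they hold if and only if $d_2=1$; for
$d\ge e^g$, they never hold.}

Our hypotheses on $A$ are stronger than those of \cite{DH} and \cite{P}, so
Pareschi's theorem is not a special case of ours. We do not know whether
$d<2^{g-1}$ suffices for {\em every} simple abelian variety, or in small
dimensions. We have not tried to optimize the lower bound on $g$.

The proof does not use generic vanishing theorems. We show that log canonical
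centers have small degree (\S\ \ref{upper}), whereas most subvarieties of a
very general abelian variety have very large degree (\S\ \ref{divis}). For the
second point, we strengthen a divisibility theorem of Engel and Schreieder
\cite{ES}, itself based on \cite{EGFS}. This leaves centers of bounded
dimension, which we exclude by an intersection argument (\S\ \ref{small}). The
ground field is $\C$.

\section{Singularities of pairs}\label{pairs}

Let $A$ be a smooth projective variety and $D$ an effective $\Q$-divisor on
$A$. A prime divisor $G$ on a smooth birational model $\mu:A'\to A$ defines a
valuation $v=\ord_G$, with {\em center} $\mu(G)$ and {\em log discrepancy}
$\alpha(v)=1+v(K_{A'/A})$. The pair $(A,D)$ is {\em log canonical} if
$v(D)\le\alpha(v)$ for all $v$, and {\em log terminal} if all these
inequalities are strict. We say that $D$ is log terminal {\em in codimension
$j$} if the zero locus of its multiplier ideal $\cI(A,D)$ has codimension $>j$.

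Assume $(A,D)$ is log canonical. Its {\em log canonical centers} are the
centers of the $v$ such that $v(D)=\alpha(v)$. We need three facts.
\begin{itemize}
\item A minimal log canonical center $Z$ is normal, and
$K_Z+\Delta\sim_\Q(K_A+D)|_Z$ for some effective $\Delta$ (Kawamata's
subadjunction, in the form of \cite{FG}).
\item If $W$ is a union of log canonical centers and $P$ is a line bundle such
that $P-K_A-D$ is ample, then $H^i(A,\cI_W\otimes P)=0$ for $i>0$
(\cite{Am}, \cite{Fu}).
\item If $D$ is a prime divisor and is the only log canonical center, the pair
is canonical, hence $D$ is normal with rational singularities
(\cite{Ko2}, Theorems 7.9 and 11.1).
\end{itemize}

\section{Very general polarized abelian varieties}\label{pav}

Let $(A,\ell)$ be a polarized abelian variety of dimension $g$ and type
$(d_1,\dots,d_g)$, with $d_1|\cdots|d_g$. Its degree is
$d=d_1\cdots d_g=\ell^g/g!$. We denote by $L$ a line bundle of class $\ell$.

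We say that $(A,\ell)$ is {\em very general} if it lies outside a suitable
countable union of proper subvarieties of the irreducible moduli space of its
type. Its Hodge classes are then polynomials in $\ell$ (\cite{BL}, Theorem
17.4.1). For a subvariety $Z$ of codimension $c$, we may thus define a positive
rational number $\delta(Z)$ by
$$[Z]=\delta(Z)\,\frac{\ell^c}{c!}.$$
Relative Chow varieties have countably many components, each proper over the
base. We may therefore also assume that {\em every} polarized abelian variety
of the same type carries an effective cycle of class $\delta(Z)\ell^c/c!$.

\section{Singularities of ample divisors}

We now state the main results, and deduce them from Propositions \ref{up},
\ref{vol}, and \ref{div}, whose proofs occupy the last three sections.

\begin{theo}\label{main}
For every $\gamma\in(1,e)$, there is an integer $g_0$ with the following
property. Let $(A,\ell)$ be a very general polarized abelian variety of
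dimension $g\ge g_0$ and degree $d\le\gamma^g$, whose type satisfies $d_2=1$.
\begin{itemize}
\item[{\rm a)}] All divisors in $\ell$ are prime and normal, with rational
singularities.
\item[{\rm b)}] If $D\in m\ell$ is not of the form $mE$ with $E\in\ell$, the
pair $(A,\frac1mD)$ is log terminal.
\end{itemize}
\end{theo}

Since $d_2>1$ implies $d\ge2^{g-1}$, the case $\gamma=2$ gives a statement that
does not involve the type.

\begin{coro}\label{cor}
For $g$ large, {\rm a)} and {\rm b)} hold on every very general polarized
abelian variety of dimension $g$ and degree $d<2^{g-1}$.
\end{coro}

By constructibility, a), and b) for any fixed $m$, then hold on a dense Zariski
open subset of the moduli space. The next proposition shows that neither the
bound $2^{g-1}$, nor the condition $d_2=1$, nor the constant $e$ can be
improved.

\begin{prop}\label{opt}
Let $(A,\ell)$ be any polarized abelian variety of dimension $g\ge2$. If
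$d_2>1$, some divisor in $\ell$ is not normal. If $d>g^g/g!$, in particular if
$d\ge e^g$, some effective $\Q$-divisor of class $\ell$ is not log canonical.
\end{prop}

\begin{proof}
Assume $d_2>1$. Multiplying the first vector of a symplectic basis of
$H_1(A,\Z)$ by $d_2/d_1$, we get an isogeny $\pi:A'\to A$ of degree $d_2/d_1$
such that $\pi^*\ell=d_2\ell'$, for some polarization $\ell'$. Take
$E'\in\ell'$ and set $E=d_1\pi_*E'$. Then $\pi^*E$ is a sum of $d_2$ translates
of $E'$, so that $E\in\ell$. Any two ample divisors meet, hence $\pi^*E$ is not
normal, and neither is $E$.

If $\ell^g>g^g$, counting conditions gives, for $m\gg0$, a divisor in $m\ell$
of multiplicity $>mg$ at the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an integer $\rho\ge2$ so large that
$\eta=\rho\log\frac{\rho}{\rho-1}$ is less than $e/\gamma$.

\medskip\noindent{\bf Step 1: degrees of subvarieties.}
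We show that there are positive integers $c_0$ and $r_0$, depending only on
$\rho$, such that for $g$ large, every subvariety $Z$ of codimension $c$
satisfies
\begin{align}
\delta(Z)&>2/(c+1)&&\text{if }2\le c\le g-r_0,\label{low1}\\
\delta(Z)&>(\rho+1)^c&&\text{if }c_0<c\le g-r_0.\label{low2}
\end{align}

Assume first $2\le c\le g/30$. Then $d_{2c}\le2$, because otherwise
$d\ge3^{14g/15}>e^g$. Since $d_2=1$, we have $d_1\cdots d_c\le2^{c-2}$. By
Proposition \ref{div}, applied with $k=c$ and with $k=2c$, the number
$\delta(Z)d_1\cdots d_c$ is an integer divisible by $p^{\lfloor c/p\rfloor}$
for every odd prime $p$. Hence
$$\delta(Z)\ge2^{2-c}\prod_{p\text{ odd}}p^{\lfloor c/p\rfloor}.$$
The series $\sum(\log p)/p$ diverges, so (\ref{low2}) holds for a suitable
$c_0$. For $c=2,3,4$, the right side is $1$, $3/2$, $3/4$. For $c\ge5$, the
primes $3$, $5$, $7$ contribute at least $2.62^c/40$ to the product, so
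$\delta(Z)\ge1.31^c/10$. In all cases, (\ref{low1}) holds.

Assume now $g/30<c\le g-r_0$. Apply Proposition \ref{div} with $k=g$ and
$n=\min(r_0,\lfloor g/(30p)\rfloor)$, for each prime $p$. With
$\vartheta(x)=\sum_{p\le x}\log p\sim x$, we get
$$\log(\delta(Z)d)\ge\sum_{i=1}^{r_0}\vartheta\Bigl(\frac{g}{30i}\Bigr)
\sim\frac g{30}\sum_{i=1}^{r_0}\frac1i .$$
Choose $r_0$ such that $\frac1{30}\sum_{i\le r_0}\frac1i>1+\log(\rho+1)$. For
$g$ large, we obtain $\delta(Z)>(\rho+1)^g$, which implies (\ref{low1}) and
(\ref{low2}).

\medskip\noindent{\bf Step 2: log canonical centers are divisors.}
Let $(A,D)$ be a log canonical pair, with $D$ of class $b\ell$ and $b\le1$.
Suppose it has a log canonical center of codimension $\ge2$, which we may take
to be minimal. By (\ref{low1}) and Proposition \ref{up}.b), its codimension is
greater than $g-r_0$.

By (\ref{low2}) and Proposition \ref{up}.a), an effective $\Q$-divisor of class
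$b'\ell$, with $b'\le\rho+1$, which is log terminal in codimension $c_0$, is log
terminal in codimension $g-r_0$. Proposition \ref{vol} therefore gives
$$g!\,d\ge\Bigl(\frac{g-r_0-c_0}{\eta}\Bigr)^{g-r_0-c_0}.$$
By Stirling's formula, $d^{1/g}\ge e/\eta-o(1)$. For $g$ large, this
contradicts $d\le\gamma^g$.

\medskip\noindent{\bf Step 3: conclusion.}
Let $D$ be an effective $\Q$-divisor of class $\ell$ which is not log terminal,
and let $b\le1$ be its log canonical threshold. By Step 2, $bD$ contains a
prime divisor $E$ with coefficient $1$. Since $d_1=1$, the class $\ell$
generates the N\'eron--Severi group, so $b=1$ and $D=E$. By Step 2 again, $E$ is
the only log canonical center of $(A,E)$, hence is normal with rational
singularities. This proves a) and b).
\end{proof}

As in \cite{DH}, one deduces a bound on the loci $\Sing_kD$ of points of
multiplicity at least $k$.

\begin{theo}\label{mult}
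Under the hypotheses of Theorem \ref{main} or Corollary \ref{cor}, we have
$\dim\Sing_{mk}D<g-k$ for all $D\in m\ell$ and $k\ge1$, except when $k=1$ and
$D=mE$, with $E\in\ell$.
\end{theo}

\begin{proof}
The blow-up of a subvariety of codimension $c$ defines a valuation of log
discrepancy $c$. Test against it the pair $(A,\frac1mD)$, which is either log
terminal or equal to a canonical pair $(A,E)$.
\end{proof}

\section{Degrees of log canonical centers}\label{upper}

The following bounds come from vanishing theorems and the covering trick of
Pardini \cite{Pa}.

\begin{prop}\label{up}
Let $(A,\ell)$ be very general and let $D$ be an effective $\Q$-divisor of class
$b\ell$.
\begin{itemize}
\item[{\rm a)}] If the zero locus of $\cI(A,D)$ has codimension $c$, its
components $Z$ of codimension $c$ satisfy $\delta(Z)\le b^c$.
\item[{\rm b)}] If $(A,D)$ is log canonical and $b\le1$, any minimal log
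canonical center $Z$ of codimension $c<g$ satisfies $\delta(Z)\le2/(c+1)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\cI$ be $\cI(A,D)$ in case a) and $\cI_Z$ in case b), and set
$P(s)=\int_A{\rm ch}(\cI)e^{s\ell}$. Let $n_A$ be multiplication by $n$. By
Nadel's theorem in case a), and by \S\ \ref{pairs} in case b), the sheaf
$n_A^*\cI\otimes L^k$ has no higher cohomology for $k>bn^2$. Its Euler
characteristic is $n^{2g}P(k/n^2)$.

If $k-3j>bn^2$, the Koszul complex shows that its restriction to the
intersection of $j$ general members of $|3L|$ has no higher cohomology either.
The $j$-th backward difference of $P$ at $k/n^2$, with step $3/n^2$, is
therefore nonnegative. Letting $n\to\infty$, we get $P^{(j)}(s)\ge0$ for
$s\ge b$.

The inequality $P^{(g-c)}(b)\ge0$ gives a). In case b), since $Z$ is normal, we
have ${\rm ch}(\cO_Z)=[Z]-\frac12[K_Z]+\cdots$, and $P^{(g-c-1)}(1)\ge0$ reads
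$$\frac{\ell^g}{(c+1)!}\ge Z\cdot\ell^{g-c}-\frac12K_Z\cdot\ell^{g-c-1}.$$
By subadjunction, the right side is at least $\frac12Z\cdot\ell^{g-c}$.
\end{proof}

\section{Log canonical centers of small dimension}\label{small}

In this section, $(A,\ell)$ is any polarized abelian variety.

\begin{prop}\label{vol}
Let $\rho\ge2$ and $c_1>c_0\ge1$ be integers. Assume that every effective
$\Q$-divisor of class $b'\ell$, with $b'\le\rho+1$, which is log terminal in
codimension $c_0$, is log terminal in codimension $c_1$. If a log canonical pair
$(A,D)$, with $D$ of class $b\ell$ and $b\le1$, has a log canonical center of
codimension $\ge c_1$, then
$$g!\,d\ge\Bigl(\frac{c_1-c_0}{\rho\log\frac\rho{\rho-1}}\Bigr)^{c_1-c_0}.$$
\end{prop}

We will intersect divisors that are very singular along the center, in the
spirit of \cite{De}. Let $Z$ be the center and $c$ its codimension. Choose
$\mu:A'\to A$ and $v=\ord_G$, with $\mu(G)=Z$, such that $v(D)$ equals
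$\alpha=\alpha(v)$.

For a holomorphic form $\omega$, let $o(\omega)$ be the order along $G$ of
$\mu^*\omega$, viewed as a section of $\Omega^\bullet_{A'}(\log G)$. For general
linear coordinates $x_1,\dots,x_g$ on the universal cover $\C^g$ of $A$, set
$$\omega_j=dx_{j+1}\wedge\dots\wedge dx_g,\qquad w_j=\alpha-o(\omega_j),\qquad
\lambda_j=w_j-w_{j-1}.$$
We have $w_0=0$. We also have $w_c=\alpha$, because $\omega_c$ is nonzero on
$Z$, hence on $G$. The first lemma refines an inequality of \cite{dFEM}.

\begin{lemm}\label{int}
The numbers $\lambda_1,\dots,\lambda_c$ are positive. If $Z$ is a component of
the intersection of effective $\Q$-divisors $D_1,\dots,D_c$, their intersection
multiplicity along $Z$ is at least $\prod_jv(D_j)/\prod_j\lambda_j$.
\end{lemm}

\begin{proof}
Center the coordinates at the image of a general point $y$ of $G$. The
functions $x_{c+1},\dots,x_g$ and an equation of $G$ are part of a coordinate
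system at $y$. Restricting to the slice $x_{c+1}=\dots=x_g=0$ changes neither
the orders nor the intersection multiplicity. We may thus work on the germ
$(\C^c,0)$, with $v$ centered at $0$ and
$\omega_j=dx_{j+1}\wedge\dots\wedge dx_c$.

We have $o(df\wedge\omega_j)\ge v(f)+o(\omega_j)$ for any function $f$. If $f$
depends only on $x_j,\dots,x_c$, then
$df\wedge\omega_j=(\partial f/\partial x_j)\,\omega_{j-1}$, hence
$$v(f)\le v(\partial f/\partial x_j)+\lambda_j.$$
In particular, $\lambda_j\ge v(x_j)>0$. Let $f$ be a nonzero polynomial and
$x^a$ its lexicographically largest monomial. Differentiating $a_1$ times in
$x_1$, then $a_2$ times in $x_2$, and so on, we get $v(f)\le\sum\lambda_ja_j$.
The monomials $x^a$ with $\sum\lambda_ja_j<t$ are therefore linearly
independent modulo the ideal $\{v\ge t\}$.

It follows that an ideal $\mathfrak a$ of finite colength has Samuel
multiplicity at least $v(\mathfrak a)^c/\prod\lambda_j$. Apply this to the
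ideal generated by equations of integral multiples of the $D_j$ on which $v$
takes the same value.
\end{proof}

\begin{lemm}\label{move}
Let $0\le j<c$ and let $\Delta$ be an effective $\Q$-divisor which is log
terminal in codimension $j$. If $k\Delta$ is integral, the sections $f$ of
$\cO_A(k\Delta)\otimes L^{3g+3}$ such that
$v(f)\ge k(v(\Delta)-w_j)-\alpha$ have a base locus of codimension $>j$.
\end{lemm}

\begin{proof}
The case $j=0$ is clear. Let $Z'$ be a subvariety of codimension $\le j$. We
look for such a section that does not vanish on $Z'$. Let $W\subset\C^g$ be the
subspace $x_{j+1}=\dots=x_g=0$, where the coordinates are general also with
respect to $Z'$, and let $U$ be its unit ball. Let $\theta$ be a theta function
with divisor $k\Delta$, and set $\varphi=\frac1k\log|\theta|^2$ and
$$\psi(x)=\log\sup\Bigl\{|F(0)|^2\Bigm|F\in\cO(U),\
\int_U|F(y)|^2e^{-\varphi(x+y)}dy\le1\Bigr\}.$$
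By Berndtsson's theorem on the variation of Bergman kernels (\cite{Be}, Theorem
1.1), $\psi$ is plurisubharmonic or identically $-\infty$. Translation by a
period adds to $\varphi$ the real part of a holomorphic function, and it adds
the same function to $\psi$.

The function $e^{-\varphi}$ is integrable near a general point of $Z'$, and the
projection of $Z'$ to $\C^g/W$ is a submersion there. By Fubini's theorem, there
is a point $x$ over $Z'$ such that $y\mapsto e^{-\varphi(x+y)}$ is integrable
near $0$ in $W$. The H\"ormander--Bombieri theorem gives $\psi(x)>-\infty$. Thus
$k\psi$ is a plurisubharmonic weight on $\cO_A(k\Delta)$ with Lelong number $0$
at $x$, and its multiplier ideal $\cI(k\psi)$ is trivial at $x$. By Nadel's
theorem and Castelnuovo--Mumford regularity, the sheaf
$\cI(k\psi)\otimes\cO_A(k\Delta)\otimes L^{3g+3}$ is globally generated.

It remains to bound $v$ on $\cI(k\psi)$. Let $z_1,\dots,z_g$ be coordinates at a
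general point of $G=\{z_1=0\}$. By the change of variables formula, it is enough
to prove
\begin{equation}\label{psi}
\psi\circ\mu\le(v(\Delta)-w_j)\log|z_1|^2+O(1).
\end{equation}
Write $\mu^*\omega_j=z_1^{o(\omega_j)}\omega'$, where $\omega'$ is a nowhere
vanishing decomposable logarithmic form. Its kernel is an integrable subbundle
of rank $j$ of $T_{A'}(-\log G)$. Some $j$ of the closed forms
$dz_1/z_1,dz_2,\dots,dz_g$ give a coframe of this subbundle, and the dual vector
fields commute. For small $z\notin G$, their flows define an injective map
$\Phi_z$ from a fixed small polydisc of $\C^j$ to $A'\smallsetminus G$, with
$\Phi_z(0)=z$, along which $|z_1|$ changes by a bounded factor.

The map $t\mapsto\mu(\Phi_z(t))-\mu(z)$ is injective with values in $U$. Since
$\omega_0=dx_1\wedge\dots\wedge dx_j\wedge\omega_j$, its Jacobian has the size
of $|z_1|^{w_j}$. The mean value inequality now gives, for some constant $C>0$,
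$$\int_U|F(y)|^2e^{-\varphi(\mu(z)+y)}dy\ge
C\,|z_1|^{2w_j-2v(\Delta)}|F(0)|^2,$$
which is (\ref{psi}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{vol}]
Say that a number $\beta$ is {\em attained at level $j$} if, for every
$\eps>0$, there are arbitrarily large integers $k$ and linear systems with base
locus of codimension $>j$ whose members $H$ satisfy
$v(\frac1kH)\ge\beta-\eps$, with $\frac1kH$ of class $b'\ell$ and
$b'\le1+\eps$.

Lemma \ref{move}, applied to the log terminal divisors $(1-\eps)D$, shows that
$\alpha-w_j$ is attained at level $j$, for all $j<c$. Take a general member $H$
of such a system at level $c_0$, with $k\ge\rho$. By Bertini's theorem,
$$\Delta=(1-\eps)D+\frac{\rho-1}kH$$
is log terminal in codimension $c_0$, hence in codimension $c_1$ if $\eps$ is
small. Apply Lemma \ref{move} to $\Delta$ and divide by $\rho$. We find that
$$\beta_j=\alpha-w_{c_0}-\frac{w_j-w_{c_0}}\rho$$
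is attained at level $j$, for $c_0\le j<c_1$.

Choose successively, for $j=0,\dots,c-1$, a divisor at level $j$ that contains
no component of the intersection of the previous ones. Use the value $\beta_j$
for $c_0\le j<c_1$, and the value $\alpha-w_j\ge\lambda_{j+1}$ for the other
$j$. These divisors meet properly and contain $Z$. Intersecting with
$\ell^{g-c}$, applying Lemma \ref{int}, and letting $\eps\to0$, we get
$$g!\,d=\ell^g\ge\prod_{j=c_0}^{c_1-1}\frac{\beta_j}{\lambda_{j+1}}.$$
Finally,
$$\sum_{j=c_0}^{c_1-1}\frac{\lambda_{j+1}}{\beta_j}
=\rho\sum_{j=c_0}^{c_1-1}\Bigl(1-\frac{\beta_{j+1}}{\beta_j}\Bigr)
\le\rho\log\frac{\beta_{c_0}}{\beta_{c_1}}\le\rho\log\frac\rho{\rho-1},$$
and the inequality of arithmetic and geometric means ends the proof.
\end{proof}

\section{Divisibility of classes of subvarieties}\label{divis}

It remains to prove the following.

\begin{prop}\label{div}
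Let $Z$ be a subvariety of codimension $c$ of a very general polarized abelian
variety of type $(d_1,\dots,d_g)$, and let $c\le k\le g$. Then
$\delta(Z)d_1\cdots d_k$ is an integer. It is divisible by $p^n$ whenever $p$ is
prime, $pn\le c\le k-n$, and $2pn\le k$.
\end{prop}

We deduce it from a statement on products. For a principally polarized abelian
variety $(X_i,\theta_i)$ of dimension $2p$, let
$\gamma_i=\theta_i^{2p-1}/(2p-1)!\in H_2(X_i,\Z)$ be the minimal class.

\begin{theo}\label{prod}
Let $p$ be a prime and $a$ an integer. Assume that every product
$X_1\times\dots\times X_n$ of principally polarized abelian varieties of
dimension $2p$ carries an effective $n$-cycle whose K\"unneth component in
$\bigotimes_iH_2(X_i,\Z)$ is $a\,\gamma_1\otimes\dots\otimes\gamma_n$. Then
$p^n$ divides $a$.
\end{theo}

The case $n=1$ is the theorem of Engel and Schreieder \cite{ES}. We use the same
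degeneration as they do, attached by the method of \cite{EGFS} to the complete
graph on $2p+1$ vertices. Our obstruction is built differently, so that it can
be multiplied over the factors.

\begin{proof}[Proof of Proposition \ref{div}]
By \S\ \ref{pav}, there is an effective cycle of class $\delta(Z)\ell^c/c!$ on
any product $A'\times A''$ of types $(d_1,\dots,d_k)$ and $(d_{k+1},\dots,d_g)$.
Restrict it to a general translate of $A'$, and push it forward by an isogeny of
degree $d_1\cdots d_k$ onto a principally polarized $(X,\theta)$. Every
$(X,\theta)$ of dimension $k$ arises in this way, hence carries an effective
cycle of class $a'\theta^c/c!$, with $a'=\delta(Z)d_1\cdots d_k$. The class
$\theta^c/c!$ is primitive, so $a'$ is an integer.

Write $c=c_1+\dots+c_n+c'$, with $p\le c_i\le2p-1$ and $0\le c'\le k-2pn$. Take
for $X$ the product of $X_1\times\dots\times X_n$ and $k-2pn$ elliptic curves.
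Push the cycle forward along $c'$ of these curves and restrict it to a general
fiber over the others. Then intersect it, for each $i$, with the pull-backs of
$2p-1-c_i$ general translates of a theta divisor of $X_i$. The hypothesis of
Theorem \ref{prod} holds with $a=a'\prod_i(2p-1)!/c_i!$, and this product is
prime to $p$.
\end{proof}

\subsection{Diagrams}
Set $\Lambda=\Z/p^n$. A {\em diagram} on a finite set $S$ is a family of finite
$\Lambda$-modules $\cA_F$, for $F\subset S$, with transitive maps
$\cA_F\to\cA_{F'}$ for $F'\subset F$. The diagram $P_F$ equal to $\Lambda$ on
the subsets of $F$, and to $0$ elsewhere, is projective. The diagram $I_F$
equal to $\Lambda$ on the sets containing $F$, and to $0$ elsewhere, is
injective. A diagram of free modules has a finite resolution by sums of the
$P_F$.

Let $V$ be a set with $2p+1$ elements and let $S_0$ be the set of its
two-element subsets. Each $s=\{x,y\}$ defines, up to sign, a root
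$v_s=x-y\in\Z^V$. For $F\subset S_0$, let $N_F\subset\Lambda^V$ be the span of
the $v_s$, $s\in F$. It is free, and the duals $M_F$ form a diagram $M$. Let
$C_\bullet(BM)$ be the complex of diagrams formed by the normalized
$\Lambda$-chains of the classifying simplicial sets of the finite groups $M_F$.
An element of $N_F$ is a $1$-cocycle on $BM_F$.

\begin{lemm}\label{steen}
In the derived category of diagrams of $\F_p$-vector spaces on $S_0$, every
morphism $(M/p)[1]\to C_\bullet(BM)/p$ is zero on homology at $F=S_0$.
\end{lemm}

The vanishing in the proof is an analog of Pirashvili's lemma in functor
homology. The use of the operation $P^0$ is related to \cite{Pe}.

\begin{proof}
In this proof, all coefficients are in $\F_p$. Dualize, and keep only those $F$
which consist of all pairs contained in the blocks of a partition of $V$. We
obtain a morphism $\zeta:C^\bullet(BM)\to N[-1]$ in the derived category of
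covariant functors on the lattice of partitions. Let $\top$ be the partition
with one block and let $N^*$ be the dual of $N_\top$. We claim:
\begin{quote}
$\Ext^i(N^{\otimes p},N)=0$ for $0<i<p$, and $\Hom(N^{\otimes p},N)$ is a free
module over the group algebra of the cyclic group $C_p$.
\end{quote}

For a partition $F$, let $Q_F$ be the projective functor equal to $\F_p$ on the
partitions coarser than $F$. We have $Q_F\otimes Q_{F'}=Q_{F\vee F'}$. Identify
a subset $\sigma$ of $V$ with the partition whose only nontrivial block is
$\sigma$. The simplicial chain complexes of the blocks give a projective
resolution of $N$ with $i$-th term $\bigoplus_{|\sigma|=i+2}Q_\sigma$. Hence
$$\RHom(N^{\otimes(j+1)},N)=\RHom(N^{\otimes j},T),\quad\text{where }
T_F^i=\bigoplus_{|\sigma|=i+2}N_{F\vee\sigma}.$$
The subcomplex $\bigoplus_\sigma N_F$ of $T_F$ has cohomology $N^*\otimes N_F$,
in degree $0$. The quotient complex is zero for $F=\top$.

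Assume $F\ne\top$. The space $N_{F\vee\sigma}/N_F$ is the kernel of the sum
$\bigoplus_\beta\F_p\to\F_p$, where $\beta$ runs over the blocks of $F$ that
meet $\sigma$. For fixed $\beta$, the sets $\sigma$ that meet $\beta$ give the
cochain complex of the simplex $V$ relative to the nonempty face
$V\smallsetminus\beta$, deprived of its first term. Its cohomology is
$\F_p^\beta$, in degree $i=0$. The cohomology of the quotient complex is
therefore $\ker(\F_p^V\twoheadrightarrow N^*)=\F_p$, in degree $0$, generated by
the cocycle $(x,y)\mapsto x-y$. We obtain a distinguished triangle
$$N^*\otimes N\to T\to J,$$
where $J$ is the quotient of the constant functor $\F_p$ by its subfunctor
$\F_{p,\top}$ supported at $\top$.

We have $\RHom(N^{\otimes j},\F_p)=(N^*)^{\otimes j}$. If
$\sigma_1\vee\dots\vee\sigma_j=\top$, then $\sum(|\sigma_i|-1)\ge2p$, so
$\RHom(N^{\otimes j},\F_{p,\top})$ lives in degrees $\ge2p-j$. For $j<p$, we
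deduce that $\Hom(N^{\otimes j},J)=(N^*)^{\otimes j}$ and
$\Ext^i(N^{\otimes j},J)=0$ for $0<i<p$. Starting from $\RHom(\F_p,N)=0$,
induction on $j$ gives the vanishing in the claim, and
$\dim\Hom(N^{\otimes p},N)=p(2p)^{p-1}$.

For each $i$, the maps
$x_1\otimes\dots\otimes x_p\mapsto f(x_1,\dots,\widehat{x_i},\dots,x_p)\,x_i$,
with $f\in(N^*)^{\otimes(p-1)}$, form a subspace of $\Hom(N^{\otimes p},N)$.
These $p$ subspaces are independent, as one sees by evaluating at generic
$x_1,\dots,x_p$ over $\overline\F_p$. They therefore span, and $C_p$ permutes
them freely. This proves the claim.

Let $W$ be the standard free resolution of $\F_p$ over $C_p$, with generators
$e_i$. Steenrod's construction gives a chain map
$W\otimes_{C_p}(C^\bullet)^{\otimes p}\to C^\bullet$ which is natural in the
simplicial set. For a $1$-cocycle $x$, it sends $e_{p-1}\otimes x^{\otimes p}$
to a cocycle cohomologous to a nonzero constant times $x$. This is the identity
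$P^0={\rm Id}$ (\cite{SE}, Chapter VII). Consider the composition
$$W\otimes_{C_p}(N[-1])^{\otimes p}\longrightarrow C^\bullet(BM)
\stackrel\zeta\longrightarrow N[-1].$$
It belongs to a group filtered by subquotients of the groups
$H^{p-1-i}(C_p,\Ext^i(N^{\otimes p},N))$, which all vanish by the claim. Hence
$\zeta$ kills the class of every $x\in N_\top$.
\end{proof}

Let now $S$ be the disjoint union of $n$ copies of $S_0$.

\begin{lemm}\label{kunneth}
Let $\zeta:M^{\boxtimes n}[n]\to C_\bullet(BM)^{\boxtimes n}$ be a morphism in
the derived category of diagrams on $S$. For all $k_i\in M_{S_0}$ and
$x_i\in N_{S_0}$, we have
$\langle x_1\otimes\dots\otimes x_n,\zeta(k_1\otimes\dots\otimes k_n)\rangle=0$
in $\Lambda$.
\end{lemm}

\begin{proof}
Let $P\to M$ be a finite projective resolution. Then
$K=\Hom^\bullet(P[1],C_\bullet(BM))$ is a bounded above complex of finite free
$\Lambda$-modules. Evaluating at a lift of $k_i$ and pairing with $x_i$ defines
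a chain map $\phi_i:K\to\Lambda$. By Lemma \ref{steen}, its reduction modulo $p$
is zero on cohomology, hence null-homotopic. Lifting the homotopy, we see that
$\phi_i$ is homotopic to a chain map with values in $p\Lambda$. Thus
$\phi_1\otimes\dots\otimes\phi_n$ is null-homotopic. Up to sign, the number in
the lemma is its value on $\zeta\in H^0(K^{\otimes n})$.
\end{proof}

\subsection{Descent from an alteration}
Let $B$ be a smooth variety of dimension $q=|S|$, with functions
$(u_s)_{s\in S}$ that are local coordinates at a point $0$. For a point $b$ of a
$B$-scheme, set $F(b)=\{s\mid u_s(b)=0\}$. A diagram $\cA$ defines, on every
$B$-scheme $X$, an \'etale sheaf $\cA_X$ with stalks $\cA_{F(b)}$.

\begin{lemm}\label{descent}
Let $\tau:B'\to B$ be a proper, surjective, generically finite morphism of
varieties. Let $\cA$ be a shift of a diagram of free modules and $\cB$ a bounded
above complex of diagrams. For every morphism $\zeta':\cA_{B'}\to\cB_{B'}$ in
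the derived category of \'etale sheaves, there is a morphism $\zeta:\cA\to\cB$
in the derived category of diagrams which acts on cohomology at $S$ as $\zeta'$
does at some point of $\tau^{-1}(0)$.
\end{lemm}

The proof uses the \'etale acyclicity of absolute integral closures, an idea
which also underlies \cite{Bh}.

\begin{proof}
Since $\cA$ has finite projective dimension, we may truncate $\cB$ and assume
that it is bounded. Let $R$ be the strict henselization of $\cO_{B,0}$, and let
$X$ be the normalization of $\Spec R$ in an algebraic closure $\overline K$ of
its fraction field. It is a local scheme, with closed point $x$.

The local rings of an integral normal scheme with function field $\overline K$
are strictly henselian. A constant sheaf on such a scheme is therefore the
derived direct image of its restriction to the generic point, and has no higher
cohomology.

Let $\pi:X'\to X$ be the normalization of a dominant component of
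$B'\times_BX$. By the above, $R\pi_*$ preserves finite constant sheaves. It
commutes with base change, because $\pi$ is an integral morphism followed by a
proper one. Hence $R\pi_*\cB_{X'}=\cB_X$, and the pull-back of $\zeta'$ to $X'$
comes from a morphism $\cA_X\to\cB_X$.

Let $U_F\subset X$ be the affine open set where $u_s\ne0$ for all $s\notin F$,
and let $V_{F'}\subset X$ be the closed set where $u_s=0$ for all $s\in F'$.
Then
$$\Ext^i\bigl((P_F)_X,(I_{F'})_X\bigr)=H^i(U_F\cap V_{F'},\Lambda).$$
This vanishes for $i>0$. Indeed, by \cite{Ga}, it is the cohomology of the
henselization of $U_F$ along $U_F\cap V_{F'}$, which is a limit of disjoint
unions of acyclic schemes as above. Set $O(F',F)=H^0(U_F\cap V_{F'},\Lambda)$,
for $F'\subset F$.

It suffices to find linear forms $O(F',F)\to\Lambda$ that send $1$ to $1$ and
commute with restriction to smaller intervals $[F',F]$. Indeed, resolve $\cA$ by
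a complex $P$ of sums of the $P_F$, and $\cB$ by a complex $I$ of sums of the
$I_{F'}$. These forms define a chain map
$$\RHom(\cA_X,\cB_X)=\Hom^\bullet(P_X,I_X)\longrightarrow\Hom^\bullet(P,I).$$
It turns the stalk at $x$ into the value at $S$, because $O(F',S)=\Lambda$.

The intervals $[F',F]$ are the faces of a cube. Form the corresponding chain
complex $C=\bigoplus O(F',F)$, with $O(F',F)$ in degree $|F|-|F'|$ and
differential the alternating sum of restrictions. Compatible systems of linear
forms are the linear forms on $H_0(C)$, and the elements $1\in O(F,F)$ all have
the same class. Since $\Lambda$ is self-injective, we need only show that
$O(S,S)=\Lambda$ injects into $H_0(C)$.

Filter $C$ by $|F'|$, so that $O(S,S)$ is the smallest subcomplex. The graded
piece attached to $F'$ is the augmented \v Cech complex of the cover of
$V_{F'}\smallsetminus\{x\}$ by the open sets $\{u_s\ne0\}$, $s\notin F'$. Its
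homology in degree $j$ is $H_x^{q-|F'|-j}(V_{F'},\Lambda)$. The injectivity thus
follows from
\begin{equation}\label{depth}
H^i_x(V_{F'},\Lambda)=0\qquad\text{for }i<q-|F'|.
\end{equation}

To prove (\ref{depth}), we may replace $\Lambda$ by $\F_p$. The direct image of
$\F_p$ from $X$ to $\Spec R$ is its derived direct image from
$\Spec\overline K$. It is therefore a filtered colimit of complexes
$Rj_*\mathcal V$, where $\mathcal V$ is a local system on a dense open subset of
an \'etale neighborhood of $0$ in $B$. These complexes lie in perverse degrees
$\ge q$. Restriction to the zero locus of a function lowers this bound by at
most $1$ (\cite{BBD}, Corollaire 4.1.10). After $|F'|$ restrictions, the costalk
at $0$ lies in degrees $\ge q-|F'|$, which gives (\ref{depth}).
\end{proof}

\subsection{Proof of Theorem \ref{prod}}
There is a smooth variety $B_0$, with local coordinates $(u_s)_{s\in S_0}$ at a
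point $0$, and a family of principally polarized abelian varieties of dimension
$2p$ over $\{\prod u_s\ne0\}$, with the following properties. The local system
$H_1(\cdot,\Lambda)$ is constant. Near $0$, the lattice spanned by the roots
$v_s$ is a Lagrangian direct summand of $H_1(\cdot,\Z)$, and the monodromy
around $u_s=0$ is a positive power of the transvection along $v_s$. One may take
the chart given by the principal cone in the second Voronoi compactification
with level $3p^n$ structure; see also \cite{EGFS}, \S\ 1.3.

Let $(X_t)$ be the product family over $B=B_0^n$. For $F\subset S$, write again
$N_F$ and $M_F$ for the direct sums of the corresponding modules over the $n$
factors. Consider the weight filtration on $H_1(X_t,\Z)$ along a disc centered
at $b\in B$. Modulo $p^n$, the lattice $W_{-2}$ becomes $N_{F(b)}$, and the
polarization identifies ${\rm gr}^W_0$ with $M_{F(b)}$. This is clear near $0$.
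It holds everywhere once $B$ is shrunk so that its strata are irreducible and
contain $0$ in their closures.

By countability of the components of the relative Chow variety, the geometric
generic fiber carries a cycle as in the theorem. Choose $x_i\in N_{S_0}$ and
$k_i\in M_{S_0}$ with $\langle x_i,k_i\rangle=1$. View $x_i$ as a class in
$H^1(X_t,\Lambda)$ through the $i$-th summand of ${\rm gr}^W_0$, and extend the
linear form $k_i$ on $W_{-2}$ to a class in $H^1(\cdot,\Lambda)$ of the $i$-th
factor. The integral of $x_1\cdots x_nk_1\cdots k_n$ on the cycle is $\pm a$. It
suffices to show that its integral on each component $Z$ is zero in $\Lambda$.

\medskip\noindent{\bf Dual complexes.}
By semistable reduction \cite{ALT}, there are an alteration $\tau:B'\to B$ and a
projective morphism $Y\to B'$ of smooth varieties, whose geometric generic fiber
maps birationally onto $Z$, with local equations $t_i=\prod_{j\in I_i}y_j$. Here
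the sets $I_i$ are disjoint, and the $t_i$ and $y_j$ define components of simple
normal crossing divisors.

For $b\in B'$, let $\Sigma_b$ be the set of strata of the fiber $Y_b$, ordered by
inclusion of closures. Its nerve is the barycentric subdivision of the dual
complex of $Y_b$, and has dimension $\le n$. For $b'$ near $b$, forgetting the
indices $i$ with $t_i(b')\ne0$ defines an increasing map
$\Sigma_b\to\Sigma_{b'}$. The $\Sigma_b$ thus form a constructible sheaf of
finite ordered sets.

For $t$ general near $b$, we have the usual collapsing map
$r_b:Y_t\to|\Sigma_b|$. It is surjective on fundamental groups, and compatible
up to homotopy with the maps $\Sigma_b\to\Sigma_{b'}$. Its fiber over the center
of an $n$-cell $\sigma$ of the dual complex is a real $n$-torus $T_\sigma$. In
the limit mixed Hodge structure on $H_1(Y_t)$ along a general disc centered at
$b$, the kernel of $r_{b*}$ lies in $W_{-1}$, and the image of $H_1(T_\sigma)$
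lies in $W_{-2}$. Since $Y_t\to X_t$ respects weights, we obtain two
homomorphisms.
\begin{itemize}
\item[(i)] The map $H_1(Y_t,\Z)\to M_{F(b)}$ factors through a homomorphism
$H_1(\Sigma_b,\Z)\to M_{F(b)}$.
\item[(ii)] For $\xi\in H^n(X_t,\Lambda)$, the coefficient of $\sigma$ in the
cycle $r_{b*}(\xi\cap[Y_t])$ is $\pm\int_{T_\sigma}\xi$. It depends only on the
restriction of $\xi$ to $\bigwedge^nN_{F(b)}$. This defines a homomorphism
$\bigwedge^nM_{F(b)}\to H_n(\Sigma_b,\Lambda)$.
\end{itemize}
By construction, both commute with passing from $b$ to $b'$.

\medskip\noindent{\bf A morphism of complexes.}
Pull everything back to a subvariety of $Y$ that is generically finite and
surjective over $B'$, and call it $B'$ again. Then $Y\to B'$ has a section. Let
$\Sigma_b^*\subset\Sigma_b$ consist of the strata contained in the closure of
the stratum that the section meets. This subset has a greatest element, so it is
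contractible, and it maps into $\Sigma^*_{b'}$.

The homomorphism (i) defines a principal $M_{F(b)}$-covering
$\widetilde\Sigma_b$ of $\Sigma_b$, trivialized over $\Sigma_b^*$. It is unique
up to a unique isomorphism, hence compatible with passing from $b$ to $b'$. The
Borel construction yields maps of sheaves of simplicial sets
$$\Sigma_b\longleftarrow\widetilde\Sigma_b\times_{M_{F(b)}}EM_{F(b)}
\longrightarrow BM_{F(b)},$$
the first of which is a weak equivalence on stalks. The normalized chain complex
of $\Sigma_b$ vanishes above degree $n$, so it contains
$H_n(\Sigma_b,\Lambda)[n]$ as a subcomplex. Combining (ii), these maps, and the
Alexander--Whitney map, we obtain a morphism
$$\zeta':(M^{\boxtimes n})_{B'}[n]\longrightarrow C_\bullet(\Sigma,\Lambda)
\longrightarrow\bigl(C_\bullet(BM)^{\boxtimes n}\bigr)_{B'}$$
in the derived category. All the sheaves involved are algebraically
constructible with finite stalks, so we may regard them as \'etale sheaves.

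At every point of $\tau^{-1}(0)$, the construction gives
$$\langle x_1\otimes\dots\otimes x_n,\zeta'(k_1\otimes\dots\otimes k_n)\rangle
=\pm\int_Zx_1\cdots x_nk_1\cdots k_n.$$
By Lemmas \ref{descent} and \ref{kunneth}, the left side is zero. This proves
Theorem \ref{prod}.\qed

\end{document}
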